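\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pt}{\mathrm{pt}}
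\newcommand{\Db}{\mathrm{D}^b}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The K\"ahler Hodge conjecture and K3 surfaces]{The K\"ahler Hodge conjecture fails for products of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a product of K3 surfaces can carry Hodge classes which are not rational combinations of Chern classes of coherent sheaves. Every K3 surface of algebraic dimension $1$ whose Jacobian has real multiplication is a factor of such a product with three factors, and every elliptic K3 surface with a section has $27$ twists whose product is an example. Both results follow from a complete description of the Hodge classes, and of the span of the Chern classes, on products of twists. The latter corresponds to the algebraic subvarieties of the product of the Jacobians on which certain holomorphic $2$-forms vanish.
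\end{abstract}

\maketitle

\section{Introduction}

The Hodge classes of a compact K\"ahler manifold $M$ are its rational cohomology classes of type $(p,p)$; they span an algebra $\Hdg(M)$. If $M$ is not projective, it usually has too few subvarieties to account for them \cite{Zu}, and one allows coherent sheaves instead.

\begin{defn}
A class in $H^*(M,\QQ)$ is \emph{analytic} if it lies in the $\QQ$-algebra $\An(M)$ generated by the Chern classes of the coherent analytic sheaves on $M$. We say that the \emph{K\"ahler Hodge conjecture} holds for $M$ if $\An(M)=\Hdg(M)$.
\end{defn}

For projective $M$ this is the usual Hodge conjecture. Voisin \cite{V1} showed that it fails for certain complex tori of dimension $4$, by proving that all coherent sheaves on them have vanishing second Chern class.

\medskip
Products of K3 surfaces have many sheaves with non-zero Chern classes, and here the known results are positive. Buskin \cite{Bu} proved that rational Hodge isometries between projective K3 surfaces are algebraic, by deforming sheaves through products of non-projective ones. Markman \cite{M} proved that rational Hodge isometries between manifolds of K3$^{[n]}$ type are analytic, with no projectivity assumption. The recent preprint \cite{OAI} announces the Hodge conjecture for all products of projective K3 surfaces; we make no use of it. The aim of this paper is to show that the corresponding statement for arbitrary K3 surfaces is false.

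\medskip
Let $A_X$ be the algebra of Hodge endomorphisms of the rational transcendental lattice of a K3 surface $X$. If $X$ is projective, it is a totally real field or a CM field \cite{Za}. Bayer-Fluckiger, van Geemen and Sch\"utt \cite{BGS2} determined it in the non-projective case: it is totally real or a Salem field in algebraic dimension $0$, and it is $\QQ$ in algebraic dimension $1$. In the latter case $X$ is an elliptic surface, and its Jacobian $J$ is a projective K3 surface. Although the real multiplication of $J$ does not act on $X$, it still gives rise to Hodge classes, and these lead to our first main result.

\begin{theo}\label{three}
Let $X$ be a K3 surface of algebraic dimension $1$ with Jacobian $J$. Suppose that $A_J$ is neither $\QQ$ nor an imaginary quadratic field. Then there is a K3 surface $Y$ of algebraic dimension $1$ with Jacobian $J$ such that $X\times Y\times J$ has a Hodge class of degree $6$ which is not analytic.
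\end{theo}

The class is given by the explicit formula \eqref{ce}, and $J$ can be a Kummer surface (Example \ref{examples}). The construction works in families, so the variational form of the conjecture fails as well.

\begin{coro}\label{family}
There is a holomorphic family $(M_t)_{t\in\CC}$ of products of three K3 surfaces, and a flat family of Hodge classes $c_t\in H^6(M_t,\QQ)$, such that $c_t$ is analytic if and only if $M_t$ is projective. This happens for a countable dense set of $t$.
\end{coro}

One might hope that the failure is confined to surfaces with extra endomorphisms. It is not.

\begin{theo}\label{many}
Let $J$ be any elliptic K3 surface with a section. Then there are $27$ K3 surfaces of algebraic dimension $1$ with Jacobian $J$ whose product does not satisfy the K\"ahler Hodge conjecture.
\end{theo}

Both theorems come from a computation of the two sides of the conjecture. Let $J_1,\dots,J_n$ be elliptic K3 surfaces with a section, with rational transcendental lattices $T_1,\dots,T_n$, and set
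\[
\JJ=J_1\times\dots\times J_n,\qquad \TT=T_1\oplus\dots\oplus T_n\subset H^2(\JJ,\QQ).
\]
A point $t=(t_1,\dots,t_n)\in\TT^{0,2}$ determines twists $X_{t_i}$ of the $J_i$; let $M_t$ be their product. Given a sub-Hodge structure $W\subset\TT$, we say that an irreducible subvariety $Z\subset\JJ$ is \emph{$W$-isotropic} if the holomorphic $2$-forms in $W^{2,0}$ vanish on its smooth locus.

\begin{theo}\label{structure}
Let $W\subset\TT$ be a sub-Hodge structure, and let $t\in W^{0,2}$ be general in the sense of Definition \ref{general}. Then the Fourier--Mukai transform along the elliptic fibres gives an isomorphism $\Psi:H^*(\JJ,\QQ)\to H^*(M_t,\QQ)$ such that

\medskip
{\rm (i)} $\Psi^{-1}\Hdg(M_t)$ is the space of all $\gamma\in\Hdg(\JJ)$ with $W\cdot\gamma=0$;

\medskip
{\rm (ii)} $\Psi^{-1}\An(M_t)$ is spanned by the classes of the $W$-isotropic subvarieties.
\end{theo}

Up to rational Hodge isometries of the factors, this covers every product of K3 surfaces of algebraic dimension $1$ (Remark \ref{all t}). The condition in (i) is linear, whereas (ii) imposes it on each component of a cycle separately. The counterexamples exploit this difference.

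\medskip
We do not settle the conjecture for products of two K3 surfaces. Theorem \ref{two} shows that for two twists it amounts to the existence of certain Lagrangian correspondences between projective K3 surfaces. Nor do we decide whether real multiplication is analytic in algebraic dimension $0$.

\subsubsection*{Organization of the paper}
Section \ref{s:twists} recalls the twists of an elliptic K3 surface, and Section \ref{s:chern} collects what we need on Chern classes. Section \ref{s:poincare} treats the twisted Fourier--Mukai transform. For a single surface it is due to C\u{a}ld\u{a}raru \cite{C} and, for non-algebraic twists, to Donagi and Pantev \cite{DP}; we give a direct construction which allows products and arbitrary singular fibres. The two parts of Theorem \ref{structure} are proved in Sections \ref{s:hodge} and \ref{s:analytic}. We deduce Theorem \ref{three} and Corollary \ref{family} in Section \ref{s:RM}, and Theorem \ref{many} in Section \ref{s:many}. Section \ref{s:two} deals with two factors.

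\section{K3 surfaces of algebraic dimension 1}\label{s:twists}

\subsection{Elliptic K3 surfaces}
Our reference for K3 surfaces is \cite{H2}. Let $\pi:J\to B=\PP^1$ be an elliptic K3 surface with zero section $O$. We write $f$, $s$, $\pt$ for the classes of a fibre, of $O$ and of a point, and $\sigma$ for a non-zero holomorphic $2$-form. The rational transcendental lattice $T$ is a simple polarizable Hodge structure. The field $A_J$ acts on $\sigma$ through an embedding $\delta:A_J\to\CC$, and its adjoint involution $e\mapsto\bar e$ satisfies $\delta(\bar e)=\overline{\delta(e)}$, see \cite{Za}.

For a rational Hodge structure $H$ of weight $2$, let $\pr:H\to H^{0,2}$ be the map sending a rational class to its $(0,2)$-component.

For $v\in T_\CC$, define an endomorphism $N_v$ of $H^*(J,\CC)$ which is zero on $H^0$ and $H^4$ and is given on $H^2$ by
\[
N_v(x)=(x,v)f-(x,f)v .
\]
These operators are skew for the intersection form. They commute and are nilpotent, since $N_vN_{v'}(x)=-(x,f)(v,v')f$.

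\subsection{The twists}\label{ss:twists}
The following family is classical, see \cite[\S I.5]{FM}, \cite{Ve}, \cite{H3}.

Choose a point $b\in B$ with smooth fibre and a small disc $D$ around it. Set $U=B\setminus\{b\}$ and $D^*=U\cap D$, and write $J_U$, $J_D$, $J_{D^*}$ for the inverse images in $J$. There are a coordinate $z$ on $D$, centred at $b$, and a fibre coordinate $\zeta$ such that
\[
J_D=(D\times\CC)/(\ZZ+\ZZ\tau(z)),\qquad \sigma=dz\wedge d\zeta .
\]
For $t\in T^{0,2}$ set $\lambda=(\sigma,t)/2\pi\ii$. Let $X_t$ be the surface obtained by gluing $(z,\zeta)\in J_D$ to $(z,\zeta+\lambda/z)\in J_U$ for $z\neq0$. The $X_t$ form a smooth proper family with $X_0=J$, so they are K3 surfaces. They are elliptic with Jacobian $J$. We identify $H^*(X_t,\ZZ)$ with $H^*(J,\ZZ)$ by parallel transport.

\begin{prop}\label{period}
{\rm (i)} The line $H^{2,0}(X_t)$ is spanned by $\sigma+(\sigma,t)f$. If $w\in T_\RR$ has $(0,2)$-component $t$, then $\exp(N_w)$ carries the Hodge decomposition of $J$ to that of $X_t$.

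\smallskip
{\rm (ii)} The surface $X_t$ is projective if $t\in\pr(T)$, and has algebraic dimension $1$ otherwise.

\smallskip
{\rm (iii)} Every K3 surface of algebraic dimension $1$ is of the form $X_t$ for some $J$ and $t$.
\end{prop}

\begin{proof}
(i) The gluing preserves $\sigma$, which therefore defines a holomorphic $2$-form on $X_t$. Let $\chi$ be a smooth function with compact support in $D$ which equals $1$ near $b$. Define a diffeomorphism $J\to X_t$ as the translation by $\chi\lambda/z$ in the chart $J_U$ and by $(\chi-1)\lambda/z$ in the chart $J_D$. It pulls the $2$-form back to $\sigma+\lambda z^{-1}dz\wedge\bar\partial\chi$. By Stokes' theorem,
\begin{equation}\label{stokes}
\int_D z^{-1}dz\wedge\bar\partial\chi=2\pi\ii ,
\end{equation}
so the class of this form is $\sigma+(\sigma,t)f$. This is the image of $\sigma$ under the real isometry $\exp(N_w)$.

(ii) The surface $X_t$ is projective if and only if it has a rational $(1,1)$-class $x$ with $(x,f)=1$. Indeed, a multiple of an ample class will do, and conversely $x+kf$ has positive square for $k\gg0$. By (i), such a class exists if and only if $(\sigma,t)\in(\sigma,T)$, that is, $t\in\pr(T)$.

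(iii) If $X$ has algebraic dimension $1$, then $\Pic(X)$ contains a primitive isotropic class $f$. Choose a hyperbolic plane in $H^2(X,\ZZ)$ containing $f$. The period of $X$ is $\sigma+cf$ with $c\in\CC$ and $\sigma$ orthogonal to this plane. By the surjectivity of the period map, $\sigma$ is the period of a K3 surface $J$. After changing the marking of $J$ by a sign and by reflections, $f$ is the fibre class of an elliptic fibration of $J$ with a section. If $(\sigma,t)=c$, then $X\simeq X_t$ by the Torelli theorem.
\end{proof}

\subsection{General parameters}
Let $\JJ$ and $\TT$ be as in the introduction. Every sub-Hodge structure $W\subset\TT$, and every quotient of $W$, is a direct sum of copies of the $T_i$. In particular, no non-zero quotient of $W$ is of type $(1,1)$.

\begin{defn}\label{general}
An element $t\in W^{0,2}$ is \emph{general} if there is no proper sub-Hodge structure $W'\subset W$ with $t\in (W')^{0,2}+\pr(W)$.
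\end{defn}

This excludes countably many proper affine subspaces of $W^{0,2}$, so general elements exist. If $W$ is simple, the condition is just $t\notin\pr(W)$.

\begin{lemma}\label{vanishing}
Let $t\in W^{0,2}$ be general, and let $\rho:W\to H$ be a morphism of polarizable rational Hodge structures of weight $2$. If $\rho(t)\in\pr(H)$, then $\rho=0$.
\end{lemma}

\begin{proof}
The image of $\rho$ is a direct summand of $H$, so $\rho(t)=\pr(\rho(v))$ for some $v\in W$. Then $t\in(\ker\rho)^{0,2}+\pr(v)$, whence $\ker\rho=W$.
\end{proof}

\begin{remark}\label{all t}
For arbitrary $t\in\TT^{0,2}$, choose $W$ minimal such that $t=t'+\pr(v)$ with $t'\in W^{0,2}$ and $v\in\TT$. Then $t'$ is general. By Proposition \ref{period} (i), the maps $\exp(N_{v_i})$ are rational Hodge isometries from $X_{t_i'}$ to $X_{t_i}$.
\end{remark}

\section{Chern classes and twisted sheaves}\label{s:chern}

\subsection{Chern classes}
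Let $M$ be a compact K\"ahler manifold, let $\Db(M)$ be the derived category of bounded complexes of $\cO_M$-modules with coherent cohomology, and let $\mathcal C$ be the sheaf of continuous complex functions. For $\cF\in\Db(M)$, the complex $\cF\otimes^L_{\cO}\mathcal C$ is perfect. On a compact space, a perfect complex of $\mathcal C$-modules is quasi-isomorphic to a bounded complex of vector bundles \cite[Exp.~II]{SGA6}. This gives the class $[\cF]$ in topological $K$-theory of \cite{AH}, and hence the Chern classes of $\cF$. The construction commutes with derived pull-backs and tensor products.

We use the Grothendieck--Riemann--Roch theorem in the following form \cite{L}, \cite{Gr}. If $S$ is a projective manifold and $\cF\in\Db(M\times S)$, then
\begin{equation}\label{GRR}
\ch(Rp_{1*}\cF)=p_{1*}\bigl(\ch(\cF)\cdot p_2^*\td(S)\bigr).
\end{equation}

\begin{lemma}\label{span}
The algebra $\An(M)$ is the $\QQ$-linear span of the classes $\ch(\cF)$ with $\cF\in\Db(M)$.
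\end{lemma}

\begin{proof}
The span is a subalgebra, by the tensor product. Let $\cF_+$ and $\cF_-$ be the invariant and anti-invariant summands of $\cF\otimes^L\cF$ for the exchange of the factors. Computing with a complex of vector bundles, we see that $[\cF_+]-[\cF_-]$ is the second Adams operation applied to $[\cF]$. Hence the span is stable under the operator which is $2^k$ on $H^{2k}$, so it is graded. It is thus the algebra generated by the $\ch_k(\cF)$, and Newton's identities conclude.
\end{proof}

\subsection{Twisted sheaves}
Let $\theta=(\theta_{jkl})$ be a \v Cech $2$-cocycle with values in $\cO_M$. A \emph{$\theta$-twisted sheaf} consists of $\cO$-modules on the open sets of the cover, with gluing maps whose coboundary is $\exp(2\pi\ii\theta)$, see \cite{C}. We write $\Db(M,\theta)$ for the corresponding bounded derived category with coherent cohomology, and we refine covers without comment.

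Since $\mathcal C$ is fine, $\theta$ is the coboundary of a continuous cochain $c$, which is unique up to a coboundary. Multiplying the gluing maps by $\exp(-2\pi\ii c_{jk})$ turns twisted $\mathcal C$-modules into untwisted ones. Thus every $\cG\in\Db(M,\theta)$ has a class in topological $K$-theory and a Chern character $\ch(\cG)\in H^*(M,\QQ)$. It commutes with derived pull-backs and tensor products, where the cocycles are pulled back and added. We shall not need a twisted version of \eqref{GRR}.

\begin{lemma}\label{rank}
Let $[\theta]\in H^{0,2}(M)$ be the class of $\theta$, with $M$ connected.

\smallskip
{\rm (i)} If there is a coherent $\theta$-twisted sheaf $\cG$ of rank $r>0$, then $[\theta]\in\pr(H^2(M,\QQ))$.

\smallskip
{\rm (ii)} If $[\theta]=0$, there is a $\theta$-twisted line bundle $\cN$ with $\ch(\cN)=1$.
\end{lemma}

\begin{proof}
(i) The double dual of $\bigwedge^r\cG$ is an $r\theta$-twisted line bundle. So $r[\theta]$ has trivial image in $H^2(M,\cO^*)$, and it comes from $H^2(M,\ZZ)$.

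(ii) We can take $c$ holomorphic, and use the gluing maps $\exp(2\pi\ii c_{jk})$.
\end{proof}

\section{The Poincar\'e sheaf}\label{s:poincare}

A kernel on a product will always define a transform from the second factor to the first.

\subsection{The untwisted case}
Let $\cI$ be the ideal sheaf of the diagonal $\Delta$ in $J\times_BJ$, viewed as a sheaf on $J\times J$, and set
\[
P=\cI\otimes p_1^*\cO(O).
\]

\begin{lemma}\label{equivalence}
The sheaf $P$ is the kernel of an autoequivalence of $\Db(J)$.
\end{lemma}

\begin{proof}
This is well known; here is a short argument. The line bundles $\cO$ and $\cO(f)$ are spherical, so they define twist autoequivalences \cite{ST}. The twist by $\cO$ has kernel $\cI_\Delta[1]$, where $\cI_\Delta$ is the ideal of $\Delta$ in $J\times J$, and it sends $\cO(f)$ to $\cO(-f)[1]$. Hence the twist by $\cO(f)$ followed by the twist by $\cO$ has as its kernel, up to shift, the cone of a map
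\[
\cO(-f)\boxtimes\cO(-f)\longrightarrow\cI_\Delta .
\]
This map is non-zero, since the kernel of an equivalence is indecomposable. Up to a scalar, the only such map is the equation of $J\times_BJ$, so the cone is $\cI$.
\end{proof}

Define $\Psi(\gamma)=p_{1*}(\ch(P)\cdot p_2^*\gamma)$ for $\gamma\in H^*(J,\QQ)$. Up to multiplications by $\sqrt{\td(J)}$, this is the cohomological Fourier--Mukai transform. It is therefore bijective, and it preserves the spaces $\bigoplus_{p-q=k}H^{p,q}$, see \cite[\S5.2]{H1}.

\begin{lemma}\label{intertwine}
For $v\in T_\CC$ and $\gamma\in H^*(J,\CC)$ we have $N_v\Psi(\gamma)=-\Psi(v\cdot\gamma)$.
\end{lemma}

\begin{proof}
Since $[\cI]=[\cO]-[\cO(-f)\boxtimes\cO(-f)]-[\cO_\Delta]$, we have
\[
\Psi(\gamma)=\exp(s)\Bigl(\int_J\gamma-(1-f)\int_J(1-f)\gamma-\gamma\Bigr).
\]
Write $\gamma=x+\gamma'$ with $x\in T_\CC$ and $\gamma'$ a complex combination of algebraic classes, and let $r$ be the component of $\gamma$ in $H^0$. The formula gives
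\[
\Psi(\pt)=f,\qquad \Psi(x)=-x,\qquad \int_J f\cdot\Psi(\gamma')=-r ,
\]
and $\Psi(\gamma')$ is orthogonal to $T$. Thus $N_v\Psi(\gamma)=-(x,v)f+rv$. On the other hand $v\cdot\gamma=(x,v)\pt+rv$, so $\Psi(v\cdot\gamma)=(x,v)f-rv$.
\end{proof}

\subsection{The twisted case}

\begin{prop}\label{twisted P}
There are a sign $\varepsilon$, independent of $J$, and $2$-cocycles $\theta_t$ with values in $\cO_J$, linear in $t\in T^{0,2}$ and of class $\varepsilon t$, with the following property. On $X_t\times J$ there is a coherent $p_2^*\theta_t$-twisted sheaf $P_t$, supported on $X_t\times_BJ$, such that

\smallskip
{\rm (i)} over each of $U$ and $D$, it is the tensor product of $P$ with a twisted line bundle pulled back from the second factor;

\smallskip
{\rm (ii)} $\ch(P_t)=\ch(P)$.
\end{prop}

\begin{proof}
The signs left unspecified below depend only on conventions. The two charts of $X_t$ give two copies of $P$. Extending them by zero, we get coherent sheaves $P_U$ on $X_t\times J_U$ and $P_D$ on $X_t\times J_D$. Over $D^*$ both are line bundles on the fibre product. Let $x$ be the fibre coordinate of $X_t$ in the chart $J_D$, let $y$ be that of $J$, and set $a=\lambda/z$. Then $P_U$ and $P_D$ are given by the divisors
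\[
\{x=-a\}-\{x=y-a\}\qquad\text{and}\qquad\{x=0\}-\{x=y\}.
\]
For fixed $(z,y)$ these are linearly equivalent. Hence $P_U\simeq P_D\otimes p_2^*L_\lambda$ for a line bundle $L_\lambda$ on $J_{D^*}$. Restricting to $x=0$, we see that $L_\lambda$ is $\cO((0)-(a))$ on each fibre.

As $D^*$ is Stein, $H^1(J_{D^*},\cO)=H^0(D^*,R^1\pi_*\cO)$. So there is a class $\xi$ in this group with $\int_{\pi^{-1}(z)}\xi\wedge d\zeta=1/z$. By Abel's theorem, $L_\lambda$ agrees with $\exp(\pm2\pi\ii\lambda\xi)$ on each fibre. All this holds with $\lambda$ as a variable, and line bundles on $\CC\times D^*$ are trivial. Therefore we have an isomorphism
\begin{equation}\label{glue}
P_U\simeq P_D\otimes p_2^*\exp(\pm2\pi\ii\lambda\xi)
\end{equation}
which is holomorphic in $\lambda$.

Choose a finite Stein cover of $J$ subordinate to $\{J_U,J_D\}$, and represent $\xi$ by a cocycle on the induced Stein cover of $J_{D^*}$. This trivializes the line bundle in \eqref{glue} locally, and so turns \eqref{glue} into gluing maps for a twisted sheaf $P_t$ satisfying (i). Its cocycle is $\theta_t=\pm\lambda\,\partial\xi$, where $\partial\xi$ represents the image of $\xi$ under the Mayer--Vietoris map $H^1(J_{D^*},\cO)\to H^2(J,\cO)$. In Dolbeault cohomology this image is $\pm\bar\partial\chi\wedge\xi$. Integrating along the fibres and using \eqref{stokes}, we get
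\[
(\sigma,[\theta_t])=\pm2\pi\ii\lambda=\pm(\sigma,t),
\]
so $[\theta_t]=\varepsilon t$.

Finally, the $P_t$ are the derived restrictions of a single twisted sheaf on the total space of the family $X_t\times J$. Over a closed disc of parameters it has a class in topological $K$-theory. As $P_0\simeq P$, homotopy invariance gives (ii).
\end{proof}

\subsection{Products}
Let $t\in\TT^{0,2}$ and $M=M_t$. Let $\cP$ be the exterior product of the sheaves $P_{t_i}$. It is a sheaf on $M\times\JJ$ twisted by $p_2^*\theta$, where $\theta$ is a cocycle on $\JJ$ of class $\varepsilon t$. It defines a functor
\[
\Phi:\Db(\JJ,-\theta)\to\Db(M),\qquad \Phi(\cG)=Rp_{1*}(\cP\otimes^Lp_2^*\cG).
\]
From now on $\Psi$ denotes the tensor product of the maps $\Psi$ of the factors. By Proposition \ref{twisted P} (ii),
\begin{equation}\label{Psi}
\Psi(\gamma)=p_{1*}(\ch(\cP)\cdot p_2^*\gamma).
\end{equation}
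For $v=(v_i)\in\TT_\CC$, let $N_v$ be the sum of the operators $N_{v_i}$, each acting on its own K\"unneth factor. Then Lemma \ref{intertwine} holds on $\JJ$.

\begin{prop}\label{onto}
Every object of $\Db(M)$ is isomorphic to $\Phi(\cG)$ for some $\cG\in\Db(\JJ,-\theta)$.
\end{prop}

\begin{proof}
Let $\cQ=\cP^\vee[2n]$ be the shifted derived dual, viewed on $\JJ\times M$. By Grauert's theorem it defines a functor $\Phi':\Db(M)\to\Db(\JJ,-\theta)$. By flat base change and the projection formula, $\Phi\circ\Phi'$ has the untwisted kernel
\[
\cR=Rp_{13*}(p_{12}^*\cP\otimes^Lp_{23}^*\cQ)\in\Db(M\times M).
\]
The complex in parentheses is supported on $M\times_{B^n}\JJ\times_{B^n}M$, so $\cR$ can be computed locally on $B^n$. Over a product of copies of $U$ and $D$, the manifold $M$ is identified with $\JJ$, and the twisted line bundles of Proposition \ref{twisted P} (i) cancel. There $\cR$ agrees with the corresponding kernel for $t=0$. The latter is the structure sheaf of the diagonal, since $P$ is the kernel of an equivalence and $P^\vee[2]$ is that of its inverse \cite[\S5.1]{H1}.

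Hence $\cR$ is a line bundle $L$ on the diagonal of $M\times M$, and $\cF\simeq\Phi(\Phi'(\cF\otimes L^{-1}))$ for all $\cF$.
\end{proof}

\section{The Hodge classes}\label{s:hodge}

In this section and the next, $t\in W^{0,2}$ is general and $M=M_t$.

\begin{prop}\label{hodge}
We have $\Hdg(M)=\{c\in\Hdg(\JJ): N_vc=0\text{ for all }v\in W\}$.
\end{prop}

\begin{proof}
By Tate twists, regard $H=H^*(\JJ,\QQ)$ and $W$ as polarizable Hodge structures of weight $0$. Then $v\otimes x\mapsto N_vx$ is a morphism $W\otimes H\to H$, and $t$ has type $(-1,1)$. Set $w=t+\bar t\in W_\RR$. By Proposition \ref{period} (i), a rational class $c$ lies in $\Hdg(M)$ if and only if $c'=\exp(-N_w)c$ lies in $H^{0,0}$. This proves the inclusion $\supset$.

Conversely, let $c\in\Hdg(M)$ be non-zero. Define $\phi_j\in\Hom(\Sym^jW,H)$ by
\[
\phi_j(v_1,\dots,v_j)=N_{v_1}\cdots N_{v_j}c,
\]
and define $\phi_j'$ in the same way with $c'$. The $\phi_j$ are rational, and the $\phi_j'$ are of type $(0,0)$. Let $m$ be maximal with $\phi_m\neq0$, and suppose that $m\geq1$. Expanding the exponential, we get
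\[
\phi_m'=\phi_m,\qquad \phi_{m-1}'=\phi_{m-1}-\phi_m(w,\cdot).
\]
By the first equality,
\[
\rho:W\to\Hom(\Sym^{m-1}W,H),\qquad v\mapsto\phi_m(v,\cdot),
\]
is a morphism of Hodge structures. By the second, $\rho(t)$ is the $(-1,1)$-component of the rational element $\phi_{m-1}$. Lemma \ref{vanishing} gives $\rho=0$, a contradiction. Hence $m=0$, so $c$ is killed by all $N_v$, and $c=c'\in\Hdg(\JJ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure} {\rm (i)}]
The map $\Psi$ is bijective and preserves $\Hdg(\JJ)$. Now apply Proposition \ref{hodge} and Lemma \ref{intertwine}.
\end{proof}

\section{The analytic classes}\label{s:analytic}

Let $I_W\subset H^*(\JJ,\QQ)$ be the span of the classes of the $W$-isotropic subvarieties. By a \emph{resolution} $g:S\to\JJ$ of an irreducible subvariety $Z$ we mean a morphism from a connected projective manifold onto $Z$ which is an isomorphism over the smooth locus of $Z$.

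\begin{lemma}\label{isotropic}
Let $g:S\to\JJ$ be a resolution of $Z$. Then $Z$ is $W$-isotropic if and only if $g^*W=0$ in $H^2(S,\QQ)$. In that case $g_*$ maps the algebraic classes of $S$ into $I_W$.
\end{lemma}

\begin{proof}
A holomorphic form on $S$ vanishes if and only if its class does. If $g^*W^{2,0}=0$, then $g^*W$ is a quotient of $W$ of type $(1,1)$, so it is zero. This proves the equivalence. If a subvariety $S'\subset S$ is generically finite over its image, then $S'\to g(S')$ is generically \'etale. The forms in $W^{2,0}$ vanish on $S'$, hence on $g(S')$.
\end{proof}

Let $Z$ be $W$-isotropic, with resolution $g$. Then $g^*t=0$, so Lemma \ref{rank} (ii) gives a $(-g^*\theta)$-twisted line bundle $\cN$ on $S$ with $\ch(\cN)=1$.

\begin{lemma}\label{standard}
For every untwisted coherent sheaf $\cH$ on $S$, we have
\[
\ch\Phi\bigl(Rg_*(\cN\otimes\cH)\bigr)=\Psi\bigl(g_*(\ch(\cH)\td(S))\bigr).
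\]
In particular, this class lies in $\Psi(I_W)$.
\end{lemma}

\begin{proof}
By flat base change and the projection formula, the complex on the left is the direct image under $M\times S\to M$ of
\[
L(1\times g)^*\cP\otimes^Lp_2^*(\cN\otimes\cH).
\]
This complex is untwisted, and its Chern character is $(1\times g)^*\ch(\cP)\cdot p_2^*\ch(\cH)$. The formula follows from \eqref{GRR} and \eqref{Psi}. As $S$ is projective, $\ch(\cH)\td(S)$ is algebraic, and Lemma \ref{isotropic} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure} {\rm (ii)}]
Let $Z$ be $W$-isotropic. The classes $\ch(\cH)\td(S)$ span the algebraic classes of $S$, including $1$. Hence $\Psi([Z])$ is analytic by Lemma \ref{standard}.

For the converse, by Lemma \ref{span} and Proposition \ref{onto} it suffices to show that $\ch\Phi(\cG)\in\Psi(I_W)$ for all $\cG\in\Db(\JJ,-\theta)$. The support of $\cG$ is a closed analytic subset of $\JJ$, so it is algebraic; we use induction on its dimension. The class $\ch\Phi(\cG)$ is additive in exact triangles. Passing to cohomology sheaves and filtering by the ideals of the components of the support, we may assume that $\cG$ is a sheaf annihilated by the ideal of a reduced irreducible subvariety $Z$, of positive rank on $Z$.

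Let $g:S\to\JJ$ be a resolution of $Z$. The twisted sheaf $g^*\cG$ has positive rank, so $g^*t\in\pr(H^2(S,\QQ))$ by Lemma \ref{rank} (i). Lemma \ref{vanishing} gives $g^*W=0$, so $Z$ is $W$-isotropic. We can therefore write $g^*\cG=\cN\otimes\cH$ with $\cH$ untwisted. The cone of
\[
\cG\longrightarrow Rg_*g^*\cG=Rg_*(\cN\otimes\cH)
\]
is supported on the singular locus of $Z$. We conclude by Lemma \ref{standard} and the induction hypothesis.
\end{proof}

\section{Real and complex multiplication}\label{s:RM}

Let $\JJ=J^3$, let $e\in A_J$, and set
\[
W=\{(v,ev,0):v\in T\}.
\]
Let $(v_k)$ be a basis of $T$, and let $(v_k^*)$ be the dual basis for the intersection form. Consider the class
\begin{equation}\label{ce}
c_e=\sum_k\bigl(v_k\otimes f\otimes ev_k^*-f\otimes v_k\otimes v_k^*\bigr)\in H^6(J^3,\QQ).
\end{equation}
It lies in $\Hdg(J^3)$, because $e$ is a Hodge endomorphism. For $v,v'\in T_\CC$ we have
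\begin{equation}\label{Nce}
N_{(v,v',0)}\,c_e=f\otimes f\otimes(ev-v').
\end{equation}
So $c_e$ is killed by $N_w$ for all $w\in W_\CC$. By Proposition \ref{period} (i), it is a Hodge class on $X_t\times X_{et}\times J$ for every $t\in T^{0,2}$.

\begin{prop}\label{not analytic}
If $e\bar e\notin\QQ$ and $t\notin\pr(T)$, then $c_e$ is not analytic on $X_t\times X_{et}\times J$.
\end{prop}

\begin{proof}
Since $W\simeq T$ is simple, $(t,et,0)\in W^{0,2}$ is general.

Let $Z$ be $W$-isotropic of dimension $d$, with resolution $g=(g_1,g_2,g_3):S\to J^3$. We claim that $g_1^*\sigma=0$. This is clear if $d<2$. Otherwise, let $h$ be an integral ample class on $S$. We have
\[
\int_S g_i^*\sigma\wedge\overline{g_i^*\sigma}\wedge h^{d-2}=n_i\,(\sigma,\bar\sigma),
\qquad\text{where}\quad n_i=\int_Sg_i^*\pt\cdot h^{d-2}\in\ZZ .
\]
The isotropy of $Z$ means that $g_1^*\sigma=-\delta(e)g_2^*\sigma$, so $n_1=|\delta(e)|^2n_2$. But $|\delta(e)|^2=\delta(e\bar e)$ is irrational, so $n_1=n_2=0$. The integral on the left is positive unless the form $g_i^*\sigma$ vanishes, and the claim follows.

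Consequently, cup product with $(\sigma,0,0)$ annihilates $I_W$. By Theorem \ref{structure} (ii) and Lemma \ref{intertwine}, the operator $N_{(\sigma,0,0)}$ annihilates every analytic class. By \eqref{Nce}, it sends $c_e$ to $\delta(e)\,f\otimes f\otimes\sigma\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
By Proposition \ref{period}, we have $X=X_t$ with $t\notin\pr(T)$. By assumption, the maximal totally real subfield of $A_J$ contains an element $a\notin\QQ$. The squares of $a$ and $a+1$ cannot both be rational, so one of these two elements is an $e$ with $e\bar e\notin\QQ$. Since $et\notin\pr(T)$, the surface $Y=X_{et}$ has algebraic dimension $1$. Now apply Proposition \ref{not analytic}.
\end{proof}

\begin{example}\label{examples}
A projective K3 surface of Picard number at least $12$ has an elliptic fibration with a section \cite[\S14.3]{H2}.

\smallskip
(i) Let $J$ be the Kummer surface of the product of two elliptic curves with complex multiplication by $\QQ(\sqrt{-1})$ and $\QQ(\sqrt{-3})$. It has Picard number $18$, and $A_J=\QQ(\sqrt{-1},\sqrt{-3})$. One can take $e=1+\sqrt3$.

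\smallskip
(ii) By \cite{BGS1}, every real quadratic field is $A_J$ for a K3 surface $J$ of Picard number $16$, and every totally real cubic field for one of Picard number $13$. Theorem \ref{three} applies to all non-projective twists of these surfaces.
\end{example}

\begin{proof}[Proof of Corollary \ref{family}]
Take $J$ and $e$ as in Example \ref{examples} (i), and consider the class $c_e$ on the family $X_t\times X_{et}\times J$ over $T^{0,2}\simeq\CC$. The projective fibres are those over the countable dense set $\pr(T)$. On the other fibres, $c_e$ is not analytic.

The endomorphism $e$ is induced by a combination of endomorphisms of the two elliptic curves, so $c_e$ is algebraic on $J^3$. Let $t=\pr(v)$ with $v\in T$. Then $\exp(N_v)$ and $\exp(N_{ev})$ are rational Hodge isometries from $H^2(J,\QQ)$ to $H^2(X_t,\QQ)$ and $H^2(X_{et},\QQ)$. Rational Hodge isometries between projective K3 surfaces are algebraic \cite{Bu}, and $\exp(N_{(v,ev,0)})$ fixes $c_e$. Hence $c_e$ is algebraic on $X_t\times X_{et}\times J$.
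\end{proof}

\section{Arbitrary elliptic K3 surfaces}\label{s:many}

We now make no assumption on $A_J$. The obstruction will come from the fact that $\bigwedge^2\CC^4$ has dimension $6$.

\subsection{A configuration of 27 vectors}
Let $V$ be a $\QQ$-vector space of dimension $7$ with a non-degenerate symmetric bilinear form $\beta$ which represents zero. The rational isotropic vectors are Zariski dense in the isotropic cone. Hence their squares span the kernel of $\beta:\Sym^2V\to\QQ$, which has dimension $27$. Choose isotropic vectors $a_1,\dots,a_{27}$ whose squares form a basis of this kernel. Any $26$ of them span $V$, because the symmetric square of a hyperplane has dimension $21$.

Let $\JJ=J^{27}$, and let $W$ be the kernel of the surjection
\begin{equation}\label{quotient}
\TT=T^{27}\longrightarrow T\otimes V,\qquad (v_i)\longmapsto\sum_iv_i\otimes a_i .
\end{equation}
Write $\sigma_i$ for the pull-back of $\sigma$ from the $i$th factor.

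\begin{lemma}\label{seven}
We have $\sigma_i\sigma_j\cdot I_W=0$ for all $i,j$.
\end{lemma}

\begin{proof}
Let $g:S\to\JJ$ be a resolution of a $W$-isotropic subvariety $Z$. The forms $g^*\sigma_i$ satisfy all linear relations satisfied by the $a_i$. So there is a linear map $\omega:V_\CC\to H^0(S,\Omega^2_S)$ with $\omega(a_i)=g^*\sigma_i$. The map
\[
\Sym^2V_\CC\to H^0(S,\Omega^4_S),\qquad a\cdot a'\mapsto\omega(a)\wedge\omega(a'),
\]
kills each $a_i^2$, since $\sigma_i$ comes from a surface. Hence there is a $4$-form $\eta$ with
\[
\omega(a)\wedge\omega(a')=\beta(a,a')\,\eta\qquad\text{for all }a,a'\in V_\CC .
\]
Suppose that $\eta\neq0$. Then $\eta$ is non-zero on some $4$-dimensional subspace $L$ of a tangent space of $S$. As $\beta$ is non-degenerate, the map $V_\CC\to\bigwedge^2L^*$ given by $a\mapsto\omega(a)|_L$ is injective. This is impossible, since $7>6$. Thus $\eta=0$, and $\sigma_i\sigma_j[Z]=g_*(g^*\sigma_i\wedge g^*\sigma_j)=0$.
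\end{proof}

\subsection{The Hodge class}

\begin{lemma}\label{gamma}
There is a class $\gamma\in\Hdg(\JJ)$ with $W\cdot\gamma=0$ such that $\sigma_i\sigma_j\gamma\neq0$ for some $i,j$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_4\in T$ and $y_1,\dots,y_4\in V$. For each of the three partitions $m=\{\{j,k\},\{l,r\}\}$ of $\{1,2,3,4\}$ into pairs, set
\[
x_m=(x_j,x_k)(x_l,x_r),\qquad y_m=\beta(y_j,y_k)\beta(y_l,y_r).
\]
The formula
\[
\ell(x_1\otimes y_1,\dots,x_4\otimes y_4)=\Bigl(\sum_mx_m\Bigr)\Bigl(\sum_my_m\Bigr)-2\sum_mx_my_m
\]
defines a symmetric $4$-linear form on $T\otimes V$. It is a morphism of Hodge structures $\Sym^4(T\otimes V)\to\QQ(-4)$. We need two of its values.

First, let $x_1=x_2\in T_\CC$ and $y_1=y_2\in V$ be isotropic. For $m=\{\{1,2\},\{3,4\}\}$ we have $x_m=y_m=0$. On the other two partitions, $x_m$ and $y_m$ take common values $x$ and $y$. Hence $\ell=4xy-4xy=0$. Thus
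\begin{equation}\label{null}
\ell(v\otimes a_i,\,v\otimes a_i,\,\cdot\,,\,\cdot\,)=0\qquad\text{for all isotropic }v\in T_\CC .
\end{equation}

Next, take the arguments $\sigma\otimes a_i$, $\sigma\otimes a_j$, $\bar\sigma\otimes a_i$, $\bar\sigma\otimes a_j$, and set $x=(\sigma,\bar\sigma)^2$ and $y=\beta(a_i,a_j)^2$. Then $(x_m)=(0,x,x)$ and $(y_m)=(y,0,y)$, so
\begin{equation}\label{nonnull}
\ell(\sigma\otimes a_i,\sigma\otimes a_j,\bar\sigma\otimes a_i,\bar\sigma\otimes a_j)=2(\sigma,\bar\sigma)^2\beta(a_i,a_j)^2 .
\end{equation}
This is non-zero for some $i,j$, because the $a_i$ span $V$.

Let $C=H^0\oplus T\oplus H^4$, a subalgebra of $H^*(J,\QQ)$ which satisfies Poincar\'e duality. The kernel of $\Sym(T_\CC)\to C_\CC$ is generated by the squares of the isotropic vectors. Indeed, if $(u_k)$ is an orthonormal basis of $T_\CC$, these squares span the same space as the elements $u_ku_l$ and $u_k^2-u_l^2$ with $k\neq l$. As $\dim T\geq2$, the ideal that they generate contains all cubic monomials.

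Pull $\ell$ back to $\Sym^4\TT$ by \eqref{quotient}. By \eqref{null}, it factors through the part of degree $8$ of $C^{\otimes27}$. So there is a Hodge class $\gamma\in C^{\otimes27}$ with $\ell(\alpha)=\int_\JJ\gamma\cdot\alpha$ for all $\alpha$ in that part. Since $\ell$ vanishes as soon as one argument lies in $W$, Poincar\'e duality in $C^{\otimes27}$ gives $W\cdot\gamma=0$. Finally, $\int_\JJ\gamma\,\sigma_i\sigma_j\bar\sigma_i\bar\sigma_j\neq0$ for some $i,j$, by \eqref{nonnull}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Choose a general $t\in W^{0,2}$. Each $a_i$ is a linear combination of the others, so each of the $27$ projections $W\to T$ is non-zero. By Lemma \ref{vanishing} we have $t_i\notin\pr(T)$, so each $X_{t_i}$ has algebraic dimension $1$. The class $\gamma$ of Lemma \ref{gamma} is not in $I_W$, by Lemma \ref{seven}. By Theorem \ref{structure}, $\Psi(\gamma)$ lies in $\Hdg(M_t)$ but not in $\An(M_t)$.
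\end{proof}

\begin{remark}
The class $\gamma$ is invariant under the orthogonal group of $T$. It is therefore a polynomial in the classes of diagonals and divisors. In particular, $\Psi(\gamma)$ is algebraic on the projective deformation $J^{27}$ of $M_t$.
\end{remark}

\section{Products of two K3 surfaces}\label{s:two}

Let $\varphi:T_1\to T_2$ be an isomorphism of Hodge structures, and let $\sigma$ span $T_1^{2,0}$. Recall that $\varphi$ is a \emph{similitude} if it multiplies the intersection form by a rational number; see \cite{Va} for the Hodge conjecture for such maps. We say that $\varphi$ is induced by a \emph{$K$-correspondence} (cf.\ \cite{V2}) if there is an irreducible surface $Z\subset J_1\times J_2$, dominating both factors, such that $p_1^*\sigma=p_2^*\varphi(\sigma)$ on the smooth locus of $Z$.

\begin{theo}\label{two}
Let $t\in T_1^{0,2}$ with $t\notin\pr(T_1)$. The K\"ahler Hodge conjecture holds for $X_t\times X_{-\varphi(t)}$ if and only if $\varphi$ is either not a similitude or is induced by a $K$-correspondence.
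\end{theo}

\begin{proof}
We apply Theorem \ref{structure} to the simple Hodge structure $W=\{(v,-\varphi v):v\in T_1\}$. Set $H_i=\Pic(J_i)_\QQ\oplus H^4(J_i,\QQ)$. The space $H_1\otimes H_2$ is spanned by products of curves and points, so it lies in $I_W$. Modulo this space, an element of $\Hdg(J_1\times J_2)$ has the form
\[
\gamma=r\,(1\otimes1)+x\otimes1+1\otimes y+\psi,
\]
with $r\in\QQ$, $x\in H_1$, $y\in H_2$ and $\psi\in T_1\otimes T_2$. View $\psi$ as a map $T_1\to T_2$, with adjoint $\psi^\dagger$. The condition $W\cdot\gamma=0$ reads
\[
v\otimes(r+y)+\pt\otimes\psi(v)=(r+x)\otimes\varphi(v)+\psi^\dagger\varphi(v)\otimes\pt
\qquad\text{for all }v\in T_1 .
\]
This holds if and only if there are $a,b\in\QQ$ with
\[
r=0,\qquad x=a\,\pt,\qquad y=b\,\pt,\qquad \psi=a\varphi,\qquad a\,\varphi^\dagger\varphi=b .
\]
If $\varphi$ is not a similitude, then $a=b=0$, and the conjecture holds.

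If $\varphi$ is a similitude, the solutions form a line. The conjecture then holds if and only if some $W$-isotropic subvariety $Z$ has a class with $a\neq0$, and hence also $b\neq0$. Such a $Z$ is a surface, and $a$ and $b$ are the degrees of its projections to $J_2$ and $J_1$. So these subvarieties are exactly the $K$-correspondences inducing $\varphi$.
\end{proof}

Thus the K\"ahler Hodge conjecture for pairs of K3 surfaces would imply that every Hodge similitude between elliptic K3 surfaces with a section is, up to a positive multiple, the action of a single irreducible Lagrangian surface. We do not know whether this is true.

\begin{thebibliography}{BGS2}

\bibitem[AH]{AH} M.~F. Atiyah, F. Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem[BGS1]{BGS1} E. Bayer-Fluckiger, B. van Geemen, M. Sch\"utt, \emph{K3 surfaces with real or complex multiplication}, arXiv preprint (2024).

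\bibitem[BGS2]{BGS2} E. Bayer-Fluckiger, B. van Geemen, M. Sch\"utt, \emph{Non-projective K3 surfaces with real or Salem multiplication}, arXiv preprint (2025).

\bibitem[Bu]{Bu} N. Buskin, \emph{Every rational Hodge isometry between two K3 surfaces is algebraic}, J. Reine Angew. Math. \textbf{755} (2019), 127--150.

\bibitem[C]{C} A. C\u{a}ld\u{a}raru, \emph{Derived categories of twisted sheaves on Calabi--Yau manifolds}, Ph.D. thesis, Cornell University, 2000.

\bibitem[DP]{DP} R. Donagi, T. Pantev, \emph{Torus fibrations, gerbes, and duality}, with an appendix by D. Arinkin, Mem. Amer. Math. Soc. \textbf{193} (2008), no. 901.

\bibitem[FM]{FM} R. Friedman, J.~W. Morgan, \emph{Smooth four-manifolds and complex surfaces}, Springer, 1994.

\bibitem[Gr]{Gr} J. Grivaux, \emph{Chern classes in Deligne cohomology for coherent analytic sheaves}, Math. Ann. \textbf{347} (2010), 249--284.

\bibitem[H1]{H1} D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

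\bibitem[H2]{H2} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[H3]{H3} D. Huybrechts, \emph{Brilliant families of K3 surfaces: twistor spaces, Brauer groups, and Noether--Lefschetz loci}, arXiv:2012.04608.

\bibitem[L]{L} R.~N. Levy, \emph{The Riemann--Roch theorem for complex spaces}, Acta Math. \textbf{158} (1987), 149--188.

\bibitem[M]{M} E. Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic}, Compos. Math. \textbf{160} (2024); arXiv:2204.00516.

\bibitem[OAI]{OAI} OpenAI, \emph{The rational Hodge conjecture for products of K3 surfaces}, preprint (2026), github.com/openai/math.

\bibitem[SGA6]{SGA6} P. Berthelot, A. Grothendieck, L. Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. \textbf{225}, Springer, 1971.

\bibitem[ST]{ST} P. Seidel, R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.

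\bibitem[Va]{Va} M. Varesco, \emph{Hodge similarities, algebraic classes, and Kuga--Satake varieties}, arXiv:2304.02519.

\bibitem[Ve]{Ve} M. Verbitsky, \emph{Degenerate twistor spaces for hyperk\"ahler manifolds}, J. Geom. Phys. \textbf{91} (2015), 2--11.

\bibitem[V1]{V1} C. Voisin, \emph{A counterexample to the Hodge conjecture extended to K\"ahler varieties}, Int. Math. Res. Not. (2002), no. 20, 1057--1075.

\bibitem[V2]{V2} C. Voisin, \emph{Intrinsic pseudo-volume forms and $K$-correspondences}, in: The Fano Conference, Univ. Torino, 2004, 761--792.

\bibitem[Za]{Za} Yu.~G. Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. \textbf{341} (1983), 193--220.

\bibitem[Zu]{Zu} S. Zucker, \emph{The Hodge conjecture for cubic fourfolds}, Compositio Math. \textbf{34} (1977), 199--209.

\end{thebibliography}

\end{document}
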